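\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\classC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{\mathsf{T}}

\title{An Isomorphism Dichotomy for Finitely Defined\\ Hereditary Graph Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on every graph class characterized by finitely many forbidden induced subgraphs, the graph isomorphism problem is polynomial time solvable or isomorphism complete. This confirms a conjecture of Schweitzer. The dichotomy was previously known for one forbidden graph and, with six exceptions, for two. The proof has three parts. First, we describe a family of reductions, given by templates, that accounts for hardness in all such classes of bounded VC dimension. Second, we combine Weisfeiler-Leman refinement with a spectral refinement. In a class without templates this either disconnects a graph, after complementing between color classes, or yields a finer coloring that is determined by any one of its classes. Third, we turn this alternative into a group theoretic isomorphism test. We also show that all six open cases with two forbidden graphs are polynomial time solvable.
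\end{abstract}

\section{Introduction}

The graph isomorphism problem is the task of deciding whether two graphs differ only in the names of their vertices. Since its complexity is unknown, its restrictions are classified relative to the general problem. A graph class is \emph{isomorphism complete} if the general problem reduces in polynomial time to the problem on that class. We consider the classes of $(H_1,\ldots,H_t)$-free graphs, that is, of graphs with no induced subgraph isomorphic to any~$H_i$.

For $t=1$ the problem is polynomial time solvable if $H_1$ is an induced subgraph of $P_4$, and isomorphism complete otherwise~\cite{BC}. Kratsch and Schweitzer~\cite{KS} began the study of $t=2$. Schweitzer~\cite{Sch} proved that the same dichotomy holds for all but finitely many pairs $(H_1,H_2)$, and conjectured that it holds for every finite set of forbidden graphs. Bonamy, Bousquet, Dabrowski, Johnson, Paulusma and Pierron~\cite{BBD} then reduced the number of open pairs to six. We prove the conjecture.

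\begin{theorem}\label{thm:main}
For all graphs $H_1,\ldots,H_t$, the isomorphism problem on $(H_1,\ldots,H_t)$-free graphs is polynomial time solvable or isomorphism complete under many-one reductions.
\end{theorem}

Finiteness cannot be dropped. Unless graph isomorphism is polynomial time solvable, there are hereditary classes of intermediate complexity~\cite{OS}.

The proof gives a combinatorial criterion for the two outcomes (Theorem~\ref{thm:criterion}). We evaluate it on the six pairs left open in~\cite{BBD}. Together with that paper, this determines the complexity for every pair of forbidden graphs.

\begin{theorem}\label{thm:six}
Isomorphism of $(H_1,H_2)$-free graphs can be decided in polynomial time if $(H_1,H_2)$ is one of
\begin{gather*}
(K_3,P_7),\qquad (K_3,S_{1,2,3}),\qquad (K_4,S_{1,1,3}),\\
(\mathrm{diamond},P_1+P_5),\qquad (\mathrm{diamond},P_1+P_2+P_3),\qquad (\mathrm{gem},P_2+P_3).
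\end{gather*}
\end{theorem}

\emph{Contribution.} We develop three techniques.

The first concerns hardness. A \emph{template} subdivides an arbitrary graph and then complements the edges between some of the resulting layers. When the forbidden graphs have bounded size, a class contains a template as soon as one of its graphs shows all small pieces of it. Hence a single long path with suitable branching at both ends proves isomorphism completeness.

The second is structural. We refine a coloring until it is stable under the Weisfeiler-Leman algorithm and all pairs of color classes are quasirandom. Bounded VC dimension then forces each pair to be very sparse or very dense, and we complement the dense pairs. If the result is connected and the class has no template, we show that there is a strictly finer invariant coloring, the \emph{core}, that is recovered by marking any one of its classes and refining.

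The third is algorithmic. The permutations of the classes of the core may form a group with large alternating composition factors. However, the stabilizer of any one class is suitable for Luks's method, and this property persists throughout the recursion. So we only ever branch over the image of one class, and this cost does not accumulate.

\emph{Related work.} Templates extend the simple path encodings of~\cite{Sch}, and resemble the flipped star and clique crossings of~\cite{DMT}. Decomposing a graph after complementing between color classes is related to the colored modules of~\cite{Sch}, and is used for graphs of bounded rank width by Grohe and Neuen~\cite{GN}. Eigenspaces of bounded dimension entered isomorphism testing with~\cite{BGM}. The closest precedent for our spectral step is Neuen's algorithm for tournaments with a forbidden subtournament~\cite{Neuen}, which extends~\cite{RS} and obtains such an eigenspace from a failure of quasirandomness. Our group theoretic routines follow Luks~\cite{Luks82,Luks93}. Lemma~\ref{lem:multiset} adapts Miller's technique for hypergraphs~\cite{Miller} to sets of cosets, as Schweitzer and Wiebking~\cite{SW} did for canonization.

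\emph{Structure of the paper.} After the preliminaries (Section~\ref{sec:prelim}) we treat the reductions (Section~\ref{sec:red}). We then introduce closed colorings and the core (Section~\ref{sec:closed}), analyze classes without templates (Section~\ref{sec:local}), and give the algorithm (Section~\ref{sec:algo}). Section~\ref{sec:six} applies the criterion to the six specific classes, and Section~\ref{sec:proofs} assembles the proofs of the two theorems.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple unless stated otherwise. We write $+$ for disjoint union, and $P_n$ and $K_n$ for the path and the clique on $n$ vertices. The tree $S_{a,b,c}$ consists of three paths with $a$, $b$ and $c$ edges that share one end, its center. The \emph{diamond} is $K_4$ minus an edge, and the \emph{gem} is $P_4$ with an additional universal vertex. The set $N(E)$ consists of all vertices with a neighbor in $E$, and $N[z]=N(\{z\})\cup\{z\}$. Two vertex sets are \emph{separated} if they are disjoint and no edge joins them. A \emph{geodesic} is a shortest path between its ends.

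A \emph{coloring} is a partition $\Pi$ of the vertex set into \emph{classes}. If $E$ is a non-empty subset of a class, then $\Pi+E$ is the coloring in which $E$ is split off from that class.

\emph{Weisfeiler-Leman refinement.} Fix $k\geq3$. The $k$-dimensional Weisfeiler-Leman algorithm first colors each $k$-tuple by the classes of its entries and the ordered subgraph it induces. It then repeatedly appends to the color of a tuple the multiset, over all vertices $w$, of the $k$ colors obtained by substituting $w$ for one entry. We call the final colors \emph{WL colors}. Shorter tuples are colored by repeating their last entry. A coloring is \emph{stable} if the algorithm splits none of its classes. We use the following standard facts (see~\cite{CFI}).
\begin{enumerate}
\item[(W1)] If a tuple is drawn uniformly from a WL color, then each of its subtuples is uniform on a WL color.
\item[(W2)] The WL color of a pair determines its distance, and the number of walks between its vertices that follow any given sequence of classes. This remains true after complementing the edges between some pairs of classes.
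\item[(W3)] Refining the coloring refines the WL colors.
\end{enumerate}
Thus, for a stable coloring, a relation between two classes that is a union of WL colors is biregular. In a non-empty biregular relation between $X$ and $Y$, the neighborhood of a set $E\subseteq X$ has at least $|E||Y|/|X|$ elements.

\emph{Groups.} Permutation groups and cosets are given by generators and a representative. For a fixed constant $b$, call a finite group \emph{tame} if its non-abelian composition factors embed into $\Sym(b)$. Tameness is preserved by subgroups, quotients and extensions. A primitive tame group of degree $m$ has order at most $m^a$, where $a$ depends only on $b$~\cite{BCP}. Given a coset of a tame permutation group, one can compute in polynomial time the elements that map one given string to another, as well as its intersection with an arbitrary coset~\cite{Luks82,Luks93}. By Jordan's theorem~\cite[Theorem~14.12]{Isaacs}, a finite subgroup of the orthogonal group $O(D)$ has an abelian normal subgroup whose index is bounded in terms of $D$. Such groups are therefore tame once $b$ is large in terms of $D$.

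\section{Reductions}\label{sec:red}

\begin{definition}
A \emph{template} $T$ consists of a \emph{length} $\ell\geq3$, a symmetric function $f\colon\{0,\ldots,\ell\}^2\to\{0,1\}$, and two values $\tau_0,\tau_\ell\in\{\mathrm{star},\mathrm{clique}\}$. For a graph $Q$ we define $T^\circ(Q)$ as follows.
\begin{itemize}
\item Layer $0$ is $V(Q)$ and layer $\ell$ is $E(Q)$.
\item Each vertex $v$ is joined to each incident edge $e$ by a new path, called a \emph{link}, whose inner vertices lie in the layers $1,\ldots,\ell-1$, in this order.
\item If $\tau_0=\mathrm{clique}$, the neighbors of each vertex of layer $0$ are made pairwise adjacent. The same is done for layer $\ell$ if $\tau_\ell=\mathrm{clique}$.
\end{itemize}
The graph $T(Q)$ arises from $T^\circ(Q)$ by complementing the adjacency of any two distinct vertices whose layers $i,j$ satisfy $f(i,j)=1$. A class \emph{contains} $T$ if it contains $T(Q)$ for all $Q$.
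\end{definition}

\begin{lemma}\label{lem:hard}
A class that contains a template is isomorphism complete.
\end{lemma}
\begin{proof}
Given a non-empty graph, add five universal vertices and let $Q$ consist of $20$ disjoint copies of the result. This preserves isomorphism and non-isomorphism. Let $n=|V(Q)|$. Then $Q$ has minimum degree at least $5$, every layer has at least $n$ vertices, and $T^\circ(Q)$ has maximum degree at most $n/20$. The map $Q\mapsto T(Q)$ is isomorphism invariant, so it suffices to recover $Q$ from the uncolored graph $T(Q)$ and the number~$n$.

The neighborhoods of two vertices of $T(Q)$ differ in fewer than $n/2$ vertices exactly if their layers have the same row in $f$. This recovers the partition of the vertices by rows of $f$. Between two parts of this partition, or within one, $f$ is constant and agrees with the majority of the pairs. So we recover $T^\circ(Q)$. In $T^\circ(Q)$, the components induced by the vertices of degree at least $4$ correspond to $V(Q)$. The components induced by the other vertices correspond to $E(Q)$, and adjacency between them is incidence in $Q$.
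\end{proof}

The bipartite, the co-bipartite and the split graphs also form isomorphism complete classes~\cite{BC}. We will show that there are no further sources of hardness.

\begin{definition}
Let $k\geq3$. A class characterized by forbidden induced subgraphs with at most $k$ vertices is \emph{$k$-thin} if it contains neither all bipartite graphs, nor all co-bipartite graphs, nor all split graphs, nor a template of length at least $2k$.
\end{definition}

From now on the same number $k$ serves as the Weisfeiler-Leman dimension.

\section{Closed colorings and the core}\label{sec:closed}

Fix a small rational number $\theta>0$. For classes $X,Y$ of a colored graph $G$, possibly equal, let $A_{XY}$ be the corresponding block of the adjacency matrix. Its mean entry $p_{XY}$ is the \emph{density} of the pair. Put $B_{XY}=A_{XY}-p_{XY}J$, where $J$ is the all-ones matrix. Matrix norms are operator norms.

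\begin{definition}
A coloring is \emph{closed} if it is stable and $\|B_{XY}\|\leq\theta\sqrt{|X||Y|}$ for all classes $X,Y$.
\end{definition}

We use the following estimate twice. Let $B$ be a block matrix whose block with rows $E$ and columns $F$ has norm at most $\theta\sqrt{|E||F|}$. Suppose the non-zero blocks have total width at most $w$ in each block row, and total height at most $w'$ in each block column. Then
\begin{equation}\label{eq:block}
\|B\|\leq\theta\sqrt{ww'}.
\end{equation}
Indeed, summing over the non-zero blocks and applying the Cauchy-Schwarz inequality gives
\[
|g^\tp Bh|\leq\theta\Big(\sum|F|\,\|g_E\|^2\Big)^{1/2}\Big(\sum|E|\,\|h_F\|^2\Big)^{1/2}\leq\theta\sqrt{ww'}\,\|g\|\,\|h\|.
\]

For a stable coloring, let $Z_{XY}\subseteq\mathbb{R}^X$ be spanned by the eigenvectors of $B_{XY}B_{XY}^\tp$ with eigenvalue above $\theta^2|X||Y|$. This matrix has trace at most $|X||Y|$, so $\dim Z_{XY}\leq\theta^{-2}$. The \emph{parts} of $(X,Y)$ are the maximal subsets of $X$ on which all vectors of $Z_{XY}$ are constant. A \emph{spectral step} refines the coloring by the parts of all pairs simultaneously.

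\begin{lemma}\label{lem:closure}
Every coloring $\Pi$ has a coarsest closed refinement $\cl(\Pi)$. It is obtained in polynomial time by alternating Weisfeiler-Leman refinement and spectral steps. The finest common coarsening of a non-empty family of closed colorings is closed.
\end{lemma}
\begin{proof}
By biregularity, $Z_{XY}$ is orthogonal to the constant vectors. So a spectral step splits $X$ whenever $Z_{XY}\neq0$, and the procedure ends with a closed coloring.

Let $\Sigma$ be a closed refinement of the current coloring. We show that it also refines the next one. For Weisfeiler-Leman refinement this is (W3). For a spectral step, let $P_X$ and $P_Y$ be the orthogonal projections onto the vectors that are constant on the classes of $\Sigma$. Biregularity gives $P_XB_{XY}=B_{XY}P_Y$. The matrix $B_{XY}(I-P_Y)$ has the blocks $B_{EF}$ with $E,F\in\Sigma$, so its norm is at most $\theta\sqrt{|X||Y|}$ by~\eqref{eq:block}. Thus $\ker P_X$ is invariant under $B_{XY}B_{XY}^\tp$ and carries no eigenvalue above the threshold. Hence $Z_{XY}$ lies in the image of $P_X$, as required.

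Two vertices $x,x'$ lie in the same part exactly if the minimal polynomial of the vector $e_x-e_{x'}$ under $B_{XY}B_{XY}^\tp$ has no root above the threshold. This can be tested in polynomial time with Sturm's theorem.

Finally, let $\Pi$ be the finest common coarsening of some closed colorings. Each of them refines $\cl(\Pi)$, so $\cl(\Pi)=\Pi$.
\end{proof}

\begin{definition}
Given $\Pi$, let $\Sigma_0$ be the coloring into singletons. Let $\Sigma_{i+1}$ be the finest common coarsening of the colorings $\cl(\Pi+E)$ with $E\in\Sigma_i$. The limit of this sequence is the \emph{core} of $\Pi$, written $\core(\Pi)$.
\end{definition}

By Lemma~\ref{lem:closure}, each $\Sigma_i$ is a closed refinement of $\Pi$. It therefore refines $\cl(\Pi+E)$ for every $E\in\Sigma_i$, and so it refines $\Sigma_{i+1}$. Consequently the core exists, is isomorphism invariant, can be computed in polynomial time, and satisfies
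\begin{equation}\label{eq:core}
\cl(\Pi+E)=\core(\Pi)\qquad\text{for every class $E$ of }\core(\Pi).
\end{equation}

A pair of classes is \emph{dense} if its density exceeds $1/2$. The \emph{flip} $G_\Pi$ is obtained by replacing $A_{XY}$ with $J-A_{XY}$ for all dense pairs. This may create loops. Loops count in matrices and neighborhoods, and are otherwise ignored.

\begin{lemma}\label{lem:sparse}
Let $\classC$ be $k$-thin and let $\eps>0$. If $\theta$ is small enough, then the following holds for every $G\in\classC$ and every closed coloring $\Pi$. In $G_\Pi$, every vertex has at most $\eps|Y|$ neighbors in each class $Y$.
\end{lemma}
\begin{proof}
A hereditary class of unbounded VC dimension contains all bipartite, all co-bipartite or all split graphs~\cite{BLL}. So there is a $d$ such that in no graph of $\classC$ do the neighborhoods cut out all $2^d$ subsets of a set of $d$ vertices.

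Suppose $\eps<p_{XY}<1-\eps$. Choose $d$ vertices of $Y$, and one vertex of $X$ for each subset of $\{1,\ldots,d\}$, uniformly and independently. The indicator of the event that each of the latter has the prescribed neighbors among the former is a product of $m=d2^d$ factors $A_{xy}$ or $1-A_{xy}$. Replace these factors one at a time by $p_{XY}$ or $1-p_{XY}$. With all other vertices fixed, each replacement changes the expectation by at most $\|B_{XY}\|/\sqrt{|X||Y|}\leq\theta$. So the event has probability at least $\eps^m-m\theta$. For small $\theta$ this is positive, a contradiction.
\end{proof}

\section{Classes without templates}\label{sec:local}

The aim of this section is the following theorem.

\begin{theorem}\label{thm:core}
Let $\classC$ be $k$-thin and let $\theta$ be small enough. Let $G\in\classC$ have at least two vertices, and let $\Pi$ be a closed coloring such that $G_\Pi$ is connected. Then $\core(\Pi)\neq\Pi$.
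\end{theorem}

We fix such $G$ and $\Pi$. Throughout the section, paths, distances and neighborhoods refer to $G_\Pi$, and a class is a class of $\Pi$ unless another coloring is named. The \emph{type} of a walk is the sequence of its classes. The constants $M(L)$, $K(L)$ and $L'$ below depend only on $k$ and $L$. We will need only finitely many values of $L$. We choose $\eps<1/(2k^2)$ small enough for these values, and then $\theta$ small enough for Lemmas~\ref{lem:sparse} and~\ref{lem:meet}.

Let $\delta\leq\eps$ be the largest density of a pair of classes in $G_\Pi$. Every vertex has a neighbor, so $\delta|Y|\geq1$ for every class $Y$. Hence
\begin{equation}\label{eq:nbhd}
|N[z]\cap Y|\leq2\delta|Y|\qquad\text{for every vertex $z$ and every class $Y$.}
\end{equation}

A \emph{spider} consists of a center $y$ and $k$ disjoint paths of the same type, its legs, with two properties. First, $y$ followed by any leg is an induced path. Second, there are either no edges between different legs, or exactly the edges between all pairs of first vertices. A sequence of $k$ classes is an \emph{outlet} if the type of the legs of some spider ends with it.

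\begin{lemma}\label{lem:seed}
There is no induced path with at least $2k$ vertices whose type begins with an outlet and ends with a reversed outlet.
\end{lemma}
\begin{proof}
Suppose there is such a path. Prolong its type at both ends by the remaining classes of the legs and by the centers of the two spiders. This gives a sequence $X_0,\ldots,X_\ell$ with $\ell>2k$. Define a template $T$ by setting $f(i,j)=1$ exactly if $(X_i,X_j)$ is dense in $G$, and by choosing $\tau_0$ and $\tau_\ell$ according to the edges between the legs of the two spiders. We show that $\classC$ contains $T$, which contradicts thinness.

Let $W$ be a set of at most $k$ vertices of $T^\circ(Q)$, and consider a component of the graph it induces. There are three possibilities. It lies in at most $k$ consecutive layers of a single link, or in the layers $0,\ldots,k$ of links with a common first vertex, or in the layers $\ell-k,\ldots,\ell$ of links with a common last vertex. In each case it embeds as an induced subgraph into the path or into one of the spiders, with layer $i$ mapped into $X_i$.

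Now place the components one after another, each time replacing the embedded tuple by a uniformly random tuple of the same WL color. By (W1) its entries are uniform on their classes. By~\eqref{eq:nbhd} it is separated from the vertices already placed with probability at least $1-2k^2\eps>0$. So $T^\circ(Q)[W]$ embeds into $G_\Pi$ with layer $i$ mapped into $X_i$. The same map embeds $T(Q)[W]$ into $G$. Thus $T(Q)$ contains no forbidden graph.
\end{proof}

Outlets are found with the next lemma. The \emph{tail} of a path consists of its last $k$ vertices.

\begin{lemma}\label{lem:fan}
For every $L$ there is an $M(L)$ with the following property. Consider $M(L)$ induced paths with a common first vertex, each with at most $L$ vertices, all within the same $L$ classes. Suppose their tails have the same type, and each tail is separated from all the other paths. Then the type of the tails is an outlet.
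\end{lemma}
\begin{proof}
By Ramsey's theorem there are paths $P^0,\ldots,P^k$ of the same type that are homogeneous in the following sense. For $a<b$, equality and adjacency between the $i$-th vertex of $P^a$ and the $j$-th vertex of $P^b$ depend only on $i$ and $j$.

Let $j$ be the last position at which a vertex of one of these paths is equal or adjacent to a vertex of another. This position exists and precedes the tails. No vertex in position $j$ lies on another of the paths, since its successor would contradict the choice of $j$. By homogeneity, $P^0$ or $P^k$ therefore contains a vertex $y$ adjacent to the $j$-th vertices of the other $k$ paths. Their portions from position $j$ on are the legs of a spider with center $y$.
\end{proof}

\begin{definition}
A vertex set is \emph{$L$-local} if it lies in a ball of radius $L$ in the subgraph of $G_\Pi$ induced by at most $L$ classes.
\end{definition}

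Local sets are not much larger than the largest neighborhoods.

\begin{lemma}\label{lem:small}
For every $L$ there is a $K(L)$ such that every $L$-local subset of a class $Y$ has at most $K(L)\,\delta|Y|$ elements.
\end{lemma}
\begin{proof}
A ball as in the definition is covered by the ends of walks of boundedly many types. So fix a type with at most $L$ edges, leading from a class $X$ to $Y$. Let $R\subseteq X\times Y$ be the biregular relation of being joined by such a walk. We suppose that $R$ has density above $K\delta$ and derive a contradiction for large $K$.

A random \emph{segment} is obtained by choosing $(x,y)\in R$ uniformly, and then a uniform walk of the given type from $x$ to $y$. The probability that it joins $x$ to $y$ and has $z$ in a given position depends only on the WL color of $(x,z,y)$. So each of its vertices is uniform on its class. We concatenate $s=4(L+k+1)$ segments, traversed alternately forwards and backwards. Each is drawn conditionally on the vertex at which the previous one ends.

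Condition on this walk up to the start of some segment. The end of that segment is then uniform on more than a $K\delta$-fraction of its class. The later steps preserve uniform distributions. So from there on, each vertex of the walk takes any given value with at most $1/(K\delta)$ times the uniform probability. By~\eqref{eq:nbhd},
\begin{equation}\label{eq:spread}
\text{it lies in any given set $N[z]$ with probability at most $2/K$.}
\end{equation}
The same holds for the reversed walk.

For large $K$ it follows that, with probability at least $1/2$, all non-consecutive segments are separated. In this case a shortest path between the two ends, within the subgraph induced by the walk, meets every segment. It thus has at least $s/2$ vertices. The walk has bounded length. Hence there are a constant $p>0$, independent of $K$, and a sequence $I$ of at least $s/2$ times such that the following event $\mathcal{E}$ has probability at least $p$: the vertices visited at the times $I$ form such a shortest path. Number the positions of this path from $0$. Vertices of the first segment can only occupy positions up to $L$.

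Choose a start vertex $x$ such that $\mathcal{E}$ has conditional probability at least $p$ given $x$. Draw $M(L+k+1)$ independent walks conditioned on $x$ and $\mathcal{E}$, and keep the positions $0,\ldots,L+k$ of their paths. By~\eqref{eq:spread}, each tail vertex lies in any given $N[z]$ with probability at most $2/(Kp)$. For large $K$, the hypotheses of Lemma~\ref{lem:fan} therefore hold with positive probability. So the classes in the positions $L+1,\ldots,L+k$ form an outlet.

The same argument applies from the other end. Take a path for which $\mathcal{E}$ holds and delete its first and last $L+1$ vertices. At least $2k$ vertices remain, which contradicts Lemma~\ref{lem:seed}.
\end{proof}

We next show that one local class in a closed refinement constrains all of its classes, however far away they are.

\begin{lemma}\label{lem:global}
For every $L\geq2$ there is an $L'$ such that the following holds if $\eps$ is small enough. Let $\Sigma$ be a closed refinement of $\Pi$ that has an $L$-local class. Then for all $E\in\Sigma$ and $Y\in\Pi$,
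\begin{enumerate}
\item[(a)] $\cl(\Pi+E)$ has an $L'$-local class, and
\item[(b)] $|N(E)\cap Y|\leq K(L')\,\delta|Y|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $h=L+k+1$, $L'=L+2h+7$ and $F=N(E)\cap Y$. Let $R$ be the union of the $L$-local classes of $\Sigma$.

Between two classes of $\Sigma$, the graph $G_\Pi$ is biregular and coincides with $G_\Sigma$ or its complement. By Lemma~\ref{lem:sparse} its density there is at most $\eps$ or at least $1-\eps$. In the second case both classes are $2$-local. Hence, if $A\in\Sigma$ is not contained in $R$, every vertex has at most $\eps|A|$ neighbors in $A$. In particular $|A|\geq1/\eps$, and $|N[z]\cap A|\leq2\eps|A|$ for all $z$.

Take a shortest path from $R$ to $E$, and let $A_0\subseteq R,A_1,\ldots,A_r=E$ be its classes in $\Sigma$. By biregularity, every vertex of $A_i$ has a neighbor in $A_{i-1}$ and in $A_{i+1}$ (where these exist), and has distance $i$ from $R$. So every walk through $A_0,\ldots,A_r$ is a geodesic. If $r\leq h+4$, then $E\cup F$ is $L'$-local and we are done by Lemma~\ref{lem:small}. Assume $r\geq h+5$, and let $X_i\in\Pi$ be the class containing $A_i$.

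\emph{Claim 1. The sequence $X_{L+2},\ldots,X_h$ is an outlet.}

Let $x$ be the center of a ball witnessing that $A_0$ is $L$-local. Draw $M(L+h+1)$ independent walks $a_0,\ldots,a_h$ through $A_0,\ldots,A_h$, with a uniform start and uniform steps. Each $a_i$ is uniform on $A_i$. Join $x$ to $a_0$ by a path with at most $L$ edges inside the ball. The vertices of this path have distance at most $L$ from $R$, so they are separated from $a_{L+2},\ldots,a_h$. A shortest path from $x$ to $a_h$ within the combined walk therefore has the tail $a_{L+2},\ldots,a_h$. Each tail vertex lies in any given $N[z]$ with probability at most $2\eps$. For small $\eps$, Lemma~\ref{lem:fan} applies with positive probability. This proves the claim.

\smallskip
Let $S\subseteq X_0\times X_r$ be the relation of being joined by a geodesic of type $X_0,\ldots,X_r$. By (W2) it is a union of WL colors. Put $E^+=E\cup(N(F)\cap X_r)$, and let $Z\subseteq X_0$ be the set of vertices related by $S$ to some vertex of $E^+$.

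\emph{Claim 2. The set $Z$ is $L'$-local.}

Let $z'\in Z$, and let $P'$ be a geodesic of the given type from $z'$ to some $e'\in E^+$. Choose $e\in E$ and a vertex $y$ that is equal or adjacent to both $e$ and $e'$. Let $P$ be a walk through $A_0,\ldots,A_r$ that ends in $e$. Suppose the vertex in position $i$ of $P$ is equal or adjacent to the vertex in position $j$ of $P'$. Then $|i-j|\leq3$, because both paths are geodesics and their ends have distance at most $2$.

Assume this never happens with $\min(i,j)\leq h$. Then the positions $L+2,\ldots,h$ of each path are separated from the other path, and also from $y$ because $r\geq h+5$. Consider the subgraph induced by $y$ and the positions from $L+2$ on of both paths. In it, take a shortest path between the two vertices in position $L+2$. It begins with the positions $L+2,\ldots,h$ of $P$ and ends with those of $P'$ in reverse. This contradicts Claim~1 and Lemma~\ref{lem:seed}.

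So there is such a pair with $i,j\leq h+3$. Then $z'$ is joined to $A_0$ by a walk with at most $2h+7$ edges within the classes $X_0,\ldots,X_{h+3}$. Since $A_0$ is $L$-local, the claim follows.

\smallskip
The vertices related by $S$ to some vertex of $E$ form a non-empty subset of $Z$. By (W1) and (W3) this subset is a union of classes of $\cl(\Pi+E)$, which proves~(a). If $F$ is non-empty, then biregularity and Lemma~\ref{lem:small} give
\[
\frac{|F|}{|Y|}\leq\frac{|E^+|}{|X_r|}\leq\frac{|Z|}{|X_0|}\leq K(L')\,\delta,
\]
which proves~(b).
\end{proof}

A common coarsening chains together overlapping classes, and could in principle destroy locality. A spectral argument shows that it does not.

\begin{lemma}\label{lem:meet}
Let $L\geq2$, and let $\eps$ and $\theta$ be small enough. Consider a non-empty family of closed refinements of $\Pi$, each of which has an $L$-local class. Then their finest common coarsening has a $4$-local class.
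\end{lemma}
\begin{proof}
Choose classes $X,Y$ whose density in $G_\Pi$ is $\delta$, and let $C$ be the corresponding block of the adjacency matrix of $G_\Pi$. Its row sums are $d=\delta|Y|$ and its column sums are $d'=\delta|X|$. Put $D=CC^\tp$, and let $K=K(L')$ with $L'$ as in Lemma~\ref{lem:global}.

For a member $\Sigma$ of the family, let $C_\Sigma$ arise from $C$ by replacing each block between two classes of $\Sigma$ with its mean. The blocks of $C-C_\Sigma$ are the matrices $\pm B_{EF}$ with $E,F\in\Sigma$, and such a block vanishes unless $F\subseteq N(E)$. By Lemma~\ref{lem:global}(b) and~\eqref{eq:block},
\[
\|C-C_\Sigma\|\leq\theta K\sqrt{dd'}.
\]
Let $V_\Sigma\subseteq\mathbb{R}^X$ consist of the vectors that sum to zero on every class of $\Sigma$. By biregularity $V_\Sigma$ is invariant under $D$, and $C_\Sigma^\tp$ vanishes on it. So $V_\Sigma$ is spanned by eigenvectors of $D$ with eigenvalue at most $\lambda=\theta^2K^2dd'$.

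Let $x,x'\in X$ lie in the same class of the common coarsening. Then $g=e_x-e_{x'}$ is a sum of vectors from the spaces $V_\Sigma$. Therefore
\[
\|Dg\|^2\leq\lambda\,g^\tp Dg=\lambda\,\|C^\tp g\|^2\leq2\theta^2K^2d^2d'.
\]
On the other hand, the entries of $De_x$ sum to $dd'$. Its support is $2$-local, and so has at most $K(2)d'$ elements. Thus $\|De_x\|^2\geq d^2d'/K(2)$, and the same holds for $x'$. If $\theta^2K^2K(2)<1$, the supports of $De_x$ and $De_{x'}$ must therefore intersect. So $x'$ has distance at most $4$ from $x$ within $X\cup Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
We show by induction that each coloring $\Sigma_i$ in the definition of the core has a $4$-local class. This is clear for $\Sigma_0$. If it holds for $\Sigma_i$, apply Lemma~\ref{lem:global}(a) with $L=4$. It shows that $\cl(\Pi+E)$ has an $L'$-local class for every $E\in\Sigma_i$. Lemma~\ref{lem:meet}, applied with this $L'$, gives a $4$-local class of $\Sigma_{i+1}$.

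Hence the core has a $4$-local class. By Lemma~\ref{lem:small}, this class makes up at most a $K(4)\eps$-fraction of a class of $\Pi$. For small $\eps$ it is therefore a proper subset of that class.
\end{proof}

\section{The isomorphism test}\label{sec:algo}

We now fix $\theta$, and choose the constant $b$ so that all finite subgroups of $O(\lfloor\theta^{-2}\rfloor)$ are tame. The first lemma combines the results of recursive calls.

\begin{lemma}\label{lem:multiset}
Let $\Gamma\leq\Sym(U)$ act on an arbitrary set of objects. Suppose that $\Gamma$, or the stabilizer of a given point of $U$, is tame. Given objects $A_1,\ldots,A_m$, $B_1,\ldots,B_m$ and all the sets $\{\gamma\in\Gamma\mid A_i^\gamma=B_j\}$, we can compute the set of elements of $\Gamma$ that map the multiset of the $A_i$ onto that of the $B_j$, in time polynomial in $m$ and $|U|$.
\end{lemma}
\begin{proof}
The problem for a coset $\Lambda\sigma$ is the problem for $\Lambda$ after translating the $B_j$ by $\sigma^{-1}$. Treating the at most $|U|$ cosets of the point stabilizer separately, we may thus assume that $\Gamma$ is tame.

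If some object has no partner on the other side, the answer is empty. Otherwise the input determines which elements map any given object, or translate of one, to any other. We may treat each $\Gamma$-orbit separately and intersect the results. So assume that all objects lie in one orbit.

For $Z\subseteq U$, let $A|Z$ be the orbit of $A$ under the pointwise stabilizer of $Z$ in $\Gamma$. Then $A|U=\{A\}$, and equality of $A|Z$ and $B|Z$ can be tested by coset intersection. Elements that preserve $Z$ permute these orbits.

We solve a more general task. We are given $\Lambda\leq\Gamma$, disjoint $\Lambda$-invariant sets $Z,W_1,\ldots,W_r$ with union $Z'$, and multisets $\mathcal{A},\mathcal{B}$ of $m$ objects. All these objects lie in one orbit $A|Z$, which $\Lambda$ preserves. We seek the elements of $\Lambda$ that map the multiset $\mathcal{A}|Z'$ onto $\mathcal{B}|Z'$. We call the sets $W_i$ windows. Initially $\Lambda=\Gamma$, $Z=\emptyset$, and the only window is $U$.

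\emph{(One window of size $1$.)} The orbit $A|Z$ splits into at most $|U|$ orbits with respect to $Z'$. The task is a string isomorphism problem for the action of $\Lambda$ on these.

\emph{(One larger window.)} If $\Lambda$ is intransitive on the window, replace the window by its orbits. Otherwise take a system of $q\geq2$ maximal blocks. The kernel of the action on the blocks has index at most $q^a$. Solve the task for each of its cosets, with the blocks as windows.

\emph{(Several windows.)} Solve the task for $W_1$ alone. After a translation, the solutions form a group $\Lambda'$. This group permutes the orbits $\Omega_1,\ldots,\Omega_q$ with respect to $Z\cup W_1$ that are met by $\mathcal{A}$. Both multisets have the same number $m_i$ of objects in $\Omega_i$.

For all $i,j$ in a common orbit of $\Lambda'$, solve the task for the remaining windows. Use the objects of $\mathcal{A}$ in $\Omega_i$, those of $\mathcal{B}$ in $\Omega_j$, and the coset of elements of $\Lambda'$ that map $\Omega_i$ to $\Omega_j$. Call the result $D_{ij}$. It remains to find the elements $\gamma\in\Lambda'$ with $\gamma\in D_{i,i^\gamma}$ for all $i$. Luks's recursion for string isomorphism on $\{1,\ldots,q\}$ does this in polynomial time. Its test at a single position is replaced by an intersection with the appropriate $D_{ij}$.

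By induction, the first case occurs at most $m^2\sum_i|W_i|^{a+1}$ times. For the second case this follows from $q^a\cdot q\,(|W_1|/q)^{a+1}=|W_1|^{a+1}$. For the third it follows from $\sum m_i^2=\sum m_im_j\leq m^2$, where the sums range over the pairs $(i,j)$ considered. The recursion has polynomial depth, so the running time is polynomial.
\end{proof}

From now on the colors of graphs are points of a set $U$, on which a group $\Gamma$ acts. Let $\Iso_\Gamma(G,H)$ be the set of $\gamma\in\Gamma$ for which some isomorphism from $G$ to $H$ maps each vertex of color $u$ to a vertex of color $u^\gamma$. This set is empty or a coset. We say that $\Gamma$ is \emph{tame at $G$} if the stabilizer of every color that occurs in $G$ is tame.

\begin{lemma}\label{lem:step}
Let $\Gamma$ be tame at $G$. In polynomial time we can either conclude that $\Iso_\Gamma(G,H)$ is empty, or reduce its computation to that of one set $\Iso_{\Gamma^*}(G^*,H^*)$. Here $G^*$ and $H^*$ are $G$ and $H$ colored by their cores, and $\Gamma^*$ is tame at $G^*$ and acts on at most $|U|+|V(G)|$ points.
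\end{lemma}
\begin{proof}
Let $n=|V(G)|$, and let $\Sigma_G$ and $\Sigma_H$ be the two cores. For each class $E$ of either core we define a \emph{record}. This is a labeled structure that documents the computation of $\cl(\Pi+E)$, where $\Pi$ is the given coloring of the graph. Its bottom level is $U$, and it has further levels of two kinds.
\begin{enumerate}
\item Whenever vertices or tuples are recolored, we add one point for each new color. It is labeled with the definition of that color in terms of earlier points. This applies to the marking of $E$, to the start and to each round of the Weisfeiler-Leman algorithm, and to the recoloring of vertices by the parts that contain them. Distinct points have distinct labels, and the labels can be written as strings indexed by tuples of at most $k$ earlier points.
\item In a spectral step, we add one point for each part of each pair $(X,Y)$ of current colors, labeled with this pair. Any two parts $P,P'$ of the same pair, possibly equal, receive the sequence of numbers $\mathbf{1}_P^\tp(B_{XY}B_{XY}^\tp)^j\,\mathbf{1}_{P'}$ for $0\leq j\leq n$.
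\end{enumerate}
Records are isomorphism invariant and have polynomial size. By~\eqref{eq:core}, the final vertex colors of a record are the classes of the core.

Let $E\in\Sigma_G$, and let $E'$ be a class of either core. We claim that the isomorphisms between their records that restrict to elements of $\Gamma$ form a coset of a tame group (if there are any), and that this coset can be computed in polynomial time. We proceed level by level. We start with the elements of $\Gamma$ that map the color of $E$ to that of $E'$. These form a coset of a tame group by assumption.

A map extends to a level of the first kind in at most one way. The maps that extend are found by Lemma~\ref{lem:multiset}, with the labels as objects.

For a level of the second kind, consider one pair $(X,Y)$. Assign to each part $P$ the orthogonal projection of $e_x$ onto $Z_{XY}$, where $x\in P$. Distinct parts receive distinct vectors. The projection is a polynomial of degree at most $n$ in $B_{XY}B_{XY}^\tp$, so the labels determine all inner products of these vectors. This has two consequences. First, the automorphism group of the labeled structure on the parts embeds into $O(\dim Z_{XY})$, and is thus tame. Second, an isomorphism to another such structure is determined by the images of at most $\theta^{-2}$ parts whose vectors form a basis. All isomorphisms can therefore be listed in polynomial time.

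Using string isomorphism on pairs of colors, we restrict the current coset so that each pair is mapped to a pair with an isomorphic structure. We then extend the maps in all possible ways. The new group is an extension of a tame group by a direct product of tame groups. This proves the claim.

Let $C(E,E')$ be the restriction of this coset to $U$ and the classes of the core. Consider the set of bijections $\gamma\colon U\cup\Sigma_G\to U\cup\Sigma_H$ such that $\gamma\in C(E,E^\gamma)$ for all $E\in\Sigma_G$. To compute it, fix some $E_0\in\Sigma_G$. For each $E'\in\Sigma_H$, apply Lemma~\ref{lem:multiset} within the coset $C(E_0,E')$. The objects are the records up to renaming of their intermediate points, and the sets required as input are intersections with the cosets $C(\cdot,\cdot)$.

Every isomorphism from $G$ to $H$ that permutes the colors by an element of $\Gamma$ induces such a bijection. So if there is none, then $\Iso_\Gamma(G,H)$ is empty. Otherwise these bijections form a coset $\Gamma^*\sigma$ with $\Gamma^*\leq\Sym(U\cup\Sigma_G)$. The stabilizer of $E$ in $\Gamma^*$ lies in $C(E,E)$, so it is tame.

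Give the class $E$ of $G$ and the class $E^\sigma$ of $H$ the color $E$. This defines $G^*$ and $H^*$. The records specify the old color of each new class. Hence $\Iso_\Gamma(G,H)$ is the restriction of $\Iso_{\Gamma^*}(G^*,H^*)\,\sigma$ to $U$.
\end{proof}

\begin{theorem}\label{thm:algo}
Isomorphism of the graphs in a $k$-thin class can be decided in polynomial time.
\end{theorem}
\begin{proof}
We recursively compute $\Iso_\Gamma(G,H)$, where $G$ belongs to the class and $\Gamma$ is tame at $G$. Initially there is a single color and $\Gamma$ is trivial. We may assume that both graphs have $n$ vertices. The case $n=1$ only asks for the elements that map one point to another. Let $n>1$, and let $\Pi$ be the coloring of $G$.

If $\Pi$ is not closed or $G_\Pi$ is connected, we apply Lemma~\ref{lem:step} and make one recursive call. The coloring becomes strictly finer. In the first case this is because the core is closed, and in the second it follows from Theorem~\ref{thm:core}.

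Otherwise $G_\Pi$ is disconnected. Adjacency in $G$ between different components of $G_\Pi$ is determined by the dense pairs. So an element of $\Gamma$ lies in $\Iso_\Gamma(G,H)$ exactly if it satisfies two conditions.
\begin{itemize}
\item It maps the dense pairs of $G$ onto those of $H$.
\item It maps the multiset of isomorphism types of the colored graphs $G[C]$, for the components $C$ of $G_\Pi$, onto the corresponding multiset for $H$.
\end{itemize}
We first check that the two flips have the same component sizes. We then recursively compute $\Iso_\Gamma(G[C],H[C'])$ for all components $C,C'$ of equal size. Here $G[C]$ belongs to the class, and $\Gamma$ is tame at $G[C]$. Lemma~\ref{lem:multiset} now yields $\Iso_\Gamma(G,H)$.

If there are $m_s$ components of size $s$, then $\sum_s m_s^2s^2\leq n^2$. By induction, the recursion tree has at most $n^2$ leaves. Along any branch there are at most $n$ decompositions, with at most $n$ refinements before each of them. So the tree has polynomial size, and the set of colors grows by only polynomially many points along a branch.
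\end{proof}

\section{Specific classes with two forbidden subgraphs}\label{sec:six}

We show that none of the six classes of Theorem~\ref{thm:six} contains a template of length $\ell\geq14$. In each proof we suppose that $T$ is such a template, and find a forbidden graph in some $T(Q)$.

The letters $z,a,b,c,d,e$ denote consecutive layers, read in either direction, and $w$ denotes any layer. A layer $a$ is \emph{heavy} if $f(a,a)=1$ and \emph{light} otherwise. A \emph{step} $ab$ is \emph{flipped} if $f(a,b)=1$ and \emph{plain} otherwise.

For a suitable $Q$, the graph $T^\circ(Q)$ contains many pairwise separated links. We write $a_i$ for the vertex of the $i$-th link in layer $a$. Two such vertices are adjacent in $T(Q)$ exactly if $f$ takes the value $1$ on their layers, except that this is reversed for consecutive vertices of one link. Induced paths are written as words.

\begin{lemma}\label{lem:mixed}
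If $a,b,c$ are light, $f(a,c)=0$, and exactly one of $ab$ and $bc$ is flipped, then $S_{1,3,3}$ occurs.
\end{lemma}
\begin{proof}
If $bc$ is the flipped step, take $a_1b_1c_2b_3c_1b_2a_2$ together with $a_3$.
\end{proof}

\begin{lemma}\label{lem:parity}
Suppose that $P_7$ or $S_{1,2,3}$ is excluded, and that
\begin{enumerate}
\item[(i)] all layers are light,
\item[(ii)] there are no $w$ and $ab$ with $f(w,a)=f(w,b)=1$, and
\item[(iii)] $f(a,c)=0$ for all consecutive $a,b,c$.
\end{enumerate}
Then $\tau_0=\mathrm{clique}$. Moreover, either $f=0$ or a diamond occurs.
\end{lemma}
\begin{proof}
Both $P_7$ and $S_{1,2,3}$ are contained in $S_{1,3,3}$, and each is isomorphic to its bipartite complement. By Lemma~\ref{lem:mixed}, all steps are plain or all are flipped. Suppose $f(w,a)=1$ and $f(w,c)=0$. Then $f(w,b)=0$ by~(ii). So $w_4$ and the vertices $a_i,b_i,c_i$ with $i\leq3$ induce $S_{3,3,3}$ or its bipartite complement, a contradiction. Thus $f(w,a)=f(w,c)$ always holds. It follows that $f=0$, or $f(i,j)\equiv i+j\pmod 2$ for all $i,j$.

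If $\tau_0=\mathrm{star}$, then three links with a common first vertex again give $S_{3,3,3}$ or its bipartite complement. So $\tau_0=\mathrm{clique}$. If $f\neq0$, take two adjacent vertices of layer $1$ and two vertices of layer $0$ outside their links. They induce a diamond.
\end{proof}

\begin{lemma}\label{lem:K3}
The $(K_3,P_7)$-free graphs and the $(K_3,S_{1,2,3})$-free graphs contain no template of length at least $14$.
\end{lemma}
\begin{proof}
Conditions (i) and (ii) of Lemma~\ref{lem:parity} hold since there are no triangles. If $f(a,c)=1$, then both steps are plain by~(ii), and $a_1,b_1,c_1$ form a triangle. So (iii) holds as well. Hence $\tau_0=\mathrm{clique}$, and layer $1$ contains a triangle.
\end{proof}

\begin{lemma}\label{lem:diamond}
The $(\mathrm{diamond},P_1+P_5)$-free graphs and the $(\mathrm{diamond},P_1+P_2+P_3)$-free graphs contain no template of length at least $14$.
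\end{lemma}
\begin{proof}
Let $a$ be heavy. Then $ab$ is plain, as otherwise $a_1,b_1,a_2,a_3$ induce a diamond. Suppose $f(a,c)=1$. Then $c$ is heavy, as otherwise $a_1,a_2,c_3,c_4$ induce a diamond. So $bc$ is plain, and $a_1,b_1,c_1,a_2$ induce a diamond. Thus $f(a,c)=0$. The following table shows that $b$ and $c$ are heavy too.
\[
\begin{array}{lll|l|l}
b&c&bc&P_1+P_5&P_1+P_2+P_3\\\hline
\text{light}&\text{light}&\text{plain}&c_3,\ c_1b_1a_1a_2b_2&c_3,\ b_2c_2,\ a_1b_1c_1\\
\text{light}&\text{light}&\text{flipped}&a_4,\ b_1c_2b_3c_1b_2&b_2,\ a_4a_5,\ b_1c_2b_3\\
\text{light}&\text{heavy}&\text{plain}&b_3,\ a_2a_1b_1c_1c_2&b_3,\ a_4a_5,\ b_1c_1c_2\\
\text{heavy}&\text{light}&\text{plain}&c_3,\ c_1b_1b_2a_2a_3&c_3,\ a_4a_5,\ c_1b_1b_2
\end{array}
\]
So all layers are heavy or all are light.

Suppose all are heavy. Let $x,x'$ be the vertices in layer $1$ of two links with the same first vertex $v$. Let $y,y'$ be the vertices in layer $1$ of links starting at two further distinct vertices. If $x$ and $x'$ are adjacent, then $v,x,x',y$ induce a diamond. Otherwise $x,x',y,y'$ do.

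Suppose all layers are light. Condition (ii) of Lemma~\ref{lem:parity} holds, since otherwise an edge between the layers $a$ and $b$ forms a diamond with two vertices of layer $w$. To verify~(iii), assume $f(a,c)=1$. Both steps are plain by~(ii), and $b_4,\ b_1a_1c_2a_3b_3$ is a $P_1+P_5$. For the other class, choose the direction so that $d$ exists. If $f(b,d)=1$, then by~(ii) the step $cd$ is plain and $f(a,d)=0$. So $a_1,b_1,c_1,d_1$ induce a diamond. If $f(b,d)=0$, then the layers $b,c,d$ contain $P_3+P_3+P_3$ or, by Lemma~\ref{lem:mixed}, $S_{1,3,3}$. Both contain $P_1+P_2+P_3$.

Since $P_7$ contains $P_1+P_5$ and $S_{1,2,3}$ contains $P_1+P_2+P_3$, Lemma~\ref{lem:parity} applies and gives $f=0$. But then a link is an induced path that contains both of these graphs.
\end{proof}

\begin{lemma}\label{lem:K4}
The $(K_4,S_{1,1,3})$-free graphs contain no template of length at least $14$.
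\end{lemma}
\begin{proof}
As there is no $K_4$, all layers are light and $\tau_0=\mathrm{star}$. Two links with the same first vertex thus form an induced path of $T^\circ(Q)$. In this proof we use separated copies of this longer path. Its positions are $-\ell,\ldots,\ell$, and $f(i,j)$ means $f(|i|,|j|)$. We write $(x;y,y';P)$ for an $S_{1,1,3}$ with center $x$, adjacent leaves $y,y'$, and long leg $P$.

(1) \emph{If $f(a,c)=0$, then $ab$ and $bc$ are plain.} If exactly one step is flipped, use Lemma~\ref{lem:mixed}. If both are, take $(b_2;a_1,c_1;a_3b_1a_2)$.

(2) \emph{If $f(a,c)=f(b,d)=1$, then $ab$ and $cd$ are flipped.} We have $f(a,d)=0$, as otherwise suitable vertices in the positions $a,b,c,d$ form a $K_4$. Suppose $ab$ is plain. Name $\{d_1,d_2\}=\{d^+,d^-\}$ so that $d^+$ is the one adjacent to $c_1$, and let $b^-\in\{b_1,b_2\}$ be non-adjacent to $c_1$. Take $(c_1;a_3,a_4;d^+b^-d^-)$. The argument for $cd$ is symmetric.

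(3) \emph{If $f(a,c)=0$, then no $f(w,\cdot)$ takes the value $1$ on exactly one of $a,b,c$.} Both steps are plain by~(1). If the exceptional position is $a$, take $(w_4;a_2,a_3;a_1b_1c_1)$, and symmetrically for $c$. If it is $b$, take $(b_1;a_1,c_1;w_3b_2a_2)$.

By (1) and (2), a flipped step other than the first or the last forces both neighboring steps to be flipped. Since $f(-1,1)=0$, the steps at position $0$ are plain. So all steps except possibly the first and the last are plain.

Suppose $f(b,d)=1$, where all steps of $a,b,c,d,e$ are plain. Then $f(a,c)=f(c,e)=0$ by~(2). Three applications of~(3) give $f(a,d)=1$, $f(b,e)=1$ and $f(a,e)=1$. So $a_1,b_1,d_2,e_2$ form a $K_4$. Therefore $f(0,2)=f(1,3)=0$, and (3) with $w=3$ gives $f(0,3)=0$. Now three links with a common first vertex contain $S_{3,3,3}$, and hence $S_{1,1,3}$.
\end{proof}

\begin{lemma}\label{lem:gem}
The $(\mathrm{gem},P_2+P_3)$-free graphs contain no template of length at least $14$.
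\end{lemma}
\begin{proof}
We write $(x;P)$ for a gem with universal vertex $x$. Call a step $ab$ \emph{uniform} if $f(a,a)=f(a,b)=f(b,b)$. The two layers of a non-uniform step contain a $P_4$. If the step is plain, take $b_1a_1a_2b_2$ when only $a$ is heavy, and $a_1a_2b_2b_3$ when both are. If it is flipped, take $b_1a_2a_1b_2$ when only $a$ is heavy, and $a_1b_2a_3b_1$ when neither is. This gives the first of four claims.

(1) \emph{If $f(w,a)=f(w,b)=1$, then $ab$ is uniform. In particular, a flipped step joins two light or two heavy layers.}

(2) \emph{If $f(a,c)=0$, then $b$ is heavy and one of the two steps is plain. Moreover $a$ is light if $ab$ is plain, and $c$ is light if $bc$ is plain.}

Suppose first that $ab$ is plain with $a$ and $b$ light. Then the edge $a_1b_1$ is separated from a $P_3$. This is $b_2c_2c_3$ if $c$ is heavy, $b_2c_1b_3$ if $bc$ is flipped, and $a_2b_2c_2$ otherwise. So neither step is plain between light layers. Consequently the layers $b,c$ of the first three links contain a $P_3$ (namely $b_1b_2c_1$ if $bc$ is uniform). If $a$ were heavy and $ab$ plain, this $P_3$ would be separated from $a_4a_5$. Finally, suppose both steps are flipped. If the layers are light, take $b_1a_2$ and $a_1b_2c_1$. If they are heavy, take $(b_3;a_1a_2b_1c_2)$.

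(3) \emph{If $f(a,c)=1$, then $a$ and $c$ are both light or both heavy.}

Suppose $a$ is light and $c$ is heavy. If one step were flipped, the other would be uniform by~(1), and all three layers would be alike. So both steps are plain, and we take $(c_1;b_1a_1c_2a_2)$.

(4) \emph{There are no consecutive layers $z,a,b,c,d$ with $a$ light and $b$ heavy.}

Otherwise $f(z,b)=1$ by~(2), and $z$ is heavy by~(3). The steps $za$ and $ab$ are plain. Suppose $c$ is heavy. Then $f(a,c)=0$ by~(3), and $bc$ is flipped by~(2). Take $(b_1;a_1z_1b_2c_3)$ if $f(z,c)=0$, and $(z_1;a_1b_1c_2c_1)$ otherwise.

Suppose $c$ is light. Then likewise $f(b,d)=1$, the layer $d$ is heavy, and $bc$ and $cd$ are plain. By~(1) we have $f(a,d)=f(z,c)=0$. If $f(z,d)=0$, take $(b_1;a_1z_1b_2d_1)$. If $f(a,c)=1$, take $(b_1;c_1a_1z_1b_2)$. In the remaining case take $(b_1;a_1z_1d_1c_1)$.

\smallskip
By (4), the layers $2,\ldots,\ell-2$ are all heavy or all light. Among them $f(a,c)=1$ always holds, by~(2). By~(1), a step next to a flipped step is then uniform.

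\emph{(All heavy.)} All these steps are plain or all are flipped. If they are plain, then $f(a,d)=0$ by~(1), and we take $(c_1;c_2a_1b_1d_1)$. If they are flipped, then $b_3$ is adjacent to all vertices of a $P_4$. The complement of this $P_4$ is $a_1b_1c_1d_1$ if $f(a,d)=1$, and $b_1a_1d_2c_2$ otherwise.

\emph{(All light.)} No two consecutive steps are flipped, so we can choose $a,b,c,d$ with $ab$ plain. Suppose $f(a,d)=1$. Then $cd$ is plain by~(1). Name $\{i,j\}=\{1,2\}$ so that $c_i$ is the one adjacent to $b_1$, and take $(a_1;c_jd_jb_1c_i)$. Now suppose $f(a,d)=0$. If $bc$ is flipped, then $cd$ is plain and we take $(b_1;d_2c_2a_1c_3)$. If $bc$ is plain, let $d^-\in\{d_1,d_2\}$ be non-adjacent to $c_2$. Then the edge $a_1c_2$ is separated from $b_3d^-b_4$.
\end{proof}

\section{Proof of the dichotomy}\label{sec:proofs}

\begin{theorem}\label{thm:criterion}
Let $\classC$ be characterized by forbidden induced subgraphs with at most $k$ vertices, where $k\geq3$. If $\classC$ contains all bipartite graphs, all co-bipartite graphs, all split graphs, or a template of length at least $2k$, then $\classC$ is isomorphism complete. Otherwise isomorphism on $\classC$ can be decided in polynomial time.
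\end{theorem}
\begin{proof}
The first statement follows from~\cite{BC} and Lemma~\ref{lem:hard}. The second is Theorem~\ref{thm:algo}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:criterion} with $k=\max\{3,|V(H_1)|,\ldots,|V(H_t)|\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:six}]
In each of the six pairs, $H_1$ is both split and co-bipartite, $H_2$ is bipartite, and both graphs have at most seven vertices. By Lemmas~\ref{lem:K3}--\ref{lem:gem}, the six classes are $7$-thin. So Theorem~\ref{thm:criterion} applies.
\end{proof}

\section{Conclusion}

For finitely many forbidden induced subgraphs, hardness of isomorphism always has one of two explanations: the class has unbounded VC dimension, or it contains a template. The bound on the size of the forbidden graphs is used in exactly one place, Lemma~\ref{lem:seed}. There it lets us assemble arbitrarily large graphs of the class from small pieces of a single one.

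Several questions remain. Our criterion refers to templates of unbounded length, and we do not know whether it can be decided from the list of forbidden graphs. The exponent of the running time depends on these graphs through Ramsey's and Jordan's theorems, and is very large. Finally, the algorithm is an isomorphism test, and we have not attempted to turn it into a canonical labeling algorithm.

\end{document}
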